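\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ot}{\otimes}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lspan}{\operatorname{span}}

\begin{document}

\begin{center}
{\LARGE\bf Acylindrically hyperbolic group factors\\[0.5ex] are coarse up to a logarithm}
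\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
By a theorem of Voiculescu, the left-right measure of a diffuse abelian subalgebra of a free group factor is never singular. The proof counts matrix models, and it is open whether the theorem holds for hyperbolic groups or for arbitrary free products. We prove that it holds up to a logarithmic factor, for all icc acylindrically hyperbolic groups and all free products of diffuse tracial von Neumann algebras. In particular, the left-right measure always has full packing dimension. Our estimate is uniform over all completely positive maps from matrix algebras, and in that generality the logarithm is optimal. The proof uses no matrix models.
\end{abstract}

\section{Introduction}

Much of the structure of a II$_1$ factor $M$ is reflected in the bimodules ${}_P L^2(M)_Q$ over amenable subalgebras $P,Q \subset M$. When $P=Q=L^\infty([0,1])$, such a bimodule determines a measure class on $[0,1]^2$, called the \emph{left-right measure}. For a Cartan subalgebra, it is carried by countably many graphs. At the other extreme, Voiculescu proved in \cite[Corollary 7.6]{Vo96} that in a free group factor it is never singular with respect to the Lebesgue measure. This phenomenon is behind the absence of MASAs of finite multiplicity \cite{Dy97} and of thin decompositions \cite{GP98} in free group factors. Hayes extended it in \cite{Ha18} to all diffuse hyperfinite subalgebras of von Neumann algebras with positive $1$-bounded entropy.

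All these results need a large supply of matrix models. So they say nothing about free products that are not Connes embeddable, and they are not known to apply to any factor with property (T), since such factors are strongly $1$-bounded \cite{HJKE21}. Popa asked for other proofs in \cite[Section 5.1]{Po16}, observing that deformation/rigidity theory had not produced any. The example of \cite{KV16} shows that strong solidity is not enough: it is a nonamenable strongly solid factor with a MASA of multiplicity one whose left-right measure is singular. It is an open problem whether Voiculescu's theorem holds for the factors of all hyperbolic groups and for all free products.

We solve this problem up to a logarithmic factor. Let $(M,\tau)$ be a tracial von Neumann algebra and let $\varphi,\psi : M_k(\C) \to M$ be unital completely positive (ucp) maps. On $M_k(\C) \ot M_k(\C)\op$, consider the states
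$$\om_x(a \ot b\op) = \tau(x^* \varphi(a) x \psi(b)) \quad\text{and}\quad \om_{\rm c}(a \ot b\op) = \tau(\varphi(a))\,\tau(\psi(b)) \; ,$$
where $x \in M$ is a unitary. The first comes from the trivial $M$-bimodule and the second from the coarse one. We call $M$ \emph{logarithmically coarse} if for every $\eps > 0$, there exist unitaries $x_1,\ldots,x_N \in M$ and $C>0$ such that
\begin{equation}\label{eq.main}
\frac{1}{N} \sum_{i=1}^N \om_{x_i}(T) \leq \eps + C \, (\log k) \, \om_{\rm c}(T)
\end{equation}
for all $k \geq 2$, all ucp maps $\varphi,\psi : M_k(\C) \to M$ and all $0 \leq T \leq 1$ in $M_k(\C) \ot M_k(\C)\op$. In particular, \eqref{eq.main} then holds with $\om_{\rm c} = \tau \ot \tau$ on $P \ot Q\op$, for all subalgebras $P,Q \subset M$ of dimension at most $k$.

\begin{letterthm}\label{thm.A}
The following II$_1$ factors are logarithmically coarse.
\begin{enumerate}
\item The group factor $L(\Gamma)$ of any countable icc acylindrically hyperbolic group $\Gamma$.
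\item The free product of any two diffuse tracial von Neumann algebras with separable predual.
\end{enumerate}
There is no II$_1$ factor for which $\log k$ can be replaced in \eqref{eq.main} by a function that is $o(\log k)$.
\end{letterthm}

The first class contains all icc hyperbolic groups, including those with property (T), as well as the icc mapping class groups and the groups $\operatorname{Out}(\mathbb{F}_n)$, $n \geq 3$ (see \cite{Os16}). No approximation property of any kind is assumed. The theorem has the following consequences.

\begin{letterthm}\label{thm.B}
Let $M$ be one of the II$_1$ factors in Theorem \ref{thm.A}.
\begin{enumerate}
\item For every trace preserving embedding $L^\infty([0,1]) \subset M$, the left-right measure is not concentrated on any set of packing dimension less than $2$.
\item $M$ is not isomorphic to the strongly solid $s$-thin factor constructed in \cite[Section 7]{KV16}.
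\item If $M \cong L(G)$ for a finitely generated group $G$, then $G$ has purely exponential growth with respect to every finite generating set.
\end{enumerate}
\end{letterthm}

We stress what is not proved here. Voiculescu's theorem itself would follow from \eqref{eq.main} without the logarithm, for subalgebras only. The maps showing that the logarithm is needed are neither multiplicative nor trace preserving, so such an estimate may well be true, but we do not obtain it. In particular, we do not decide whether the factors in Theorem \ref{thm.A} can have a MASA of multiplicity one.

The proof of Theorem \ref{thm.A} rests on a subset of $M$ that is both free and large. In the group case, it is a free submonoid $S \subset \Gamma$ such that every element of $\Gamma$ is moved into $S$ by most members of a fixed finite family of two-sided translations. We obtain it from the standard paths in projection complexes of \cite{BBF15,BBFS19}. Large free subsemigroups also appear in the study of growth, see e.g.\ \cite{Ya19}. In Section \ref{sec.large}, we use $S$ to reduce \eqref{eq.main} to a question about the full Fock space: in how many ways can a superposition of words $v z w$ be cut at the letter $z$? We answer it in Section \ref{sec.fock}. The operator form of weak monotonicity of entropy, due to Lin, Kim and Hsieh \cite{LKH23}, provides an observable that decreases when the cut moves to the right. A positive commutator argument in the style of \cite{Ka68} then shows that each value of this observable accounts for at most one cut, and only $O(\log k)$ values are relevant.

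\section{Preliminaries}\label{sec.prelim}

Let $(M,\tau)$ be a tracial von Neumann algebra and let $I,J$ be finite sets. We view families $v = (v_i)_{i \in I}$ and $w = (w_j)_{j \in J}$ in $M$ as vectors in $L^2(M) \ot \C^I$ and $L^2(M) \ot \C^J$, and we write $\|v\|$ for the Hilbert space norm. For $x \in L^2(M)$, we put $v x w = (v_i x w_j)_{i,j}$ and $v \ot w = (v_i \ot w_j)_{i,j}$. Operators on $\C^I \ot \C^J$ act on these vectors through the indices. We denote by $\rho_v$ the positive operator on $\C^I$ given by $\Tr(\rho_v a) = \langle a v,v\rangle$. It does not change when $v$ is multiplied on either side by a unitary of $M$.

We call $v$ a \emph{column} if $\sum_i v_i^* v_i = 1$ and we call $w$ a \emph{row} if $\sum_j w_j w_j^* = 1$. Then $x \mapsto vxw$ is an isometry. When $|I|=|J|=k$, the formulas $\varphi(e_{ii'}) = v_i^* v_{i'}$ and $\psi(e_{j'j}) = w_{j'} w_j^*$ define ucp maps. Identifying $b\op$ with the transpose of $b$, we have
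\begin{equation}\label{eq.kraus}
\om_x(T) = \langle T (vxw), vxw \rangle \quad\text{and}\quad \om_{\rm c}(T) = \langle T(v \ot w), v \ot w \rangle = \Tr\bigl((\rho_v \ot \rho_w) T\bigr) \; .
\end{equation}
Conversely, let $\varphi,\psi$ be arbitrary ucp maps on $M_k(\C)$. The entries of the square roots of their Choi matrices form a column and a row with $k^2$ entries each, and \eqref{eq.kraus} holds after replacing $T$ by an amplification. So it is enough to prove \eqref{eq.main} for the states \eqref{eq.kraus}.

If $P \subset M$ is a unital $*$-subalgebra of dimension at most $k$, the identity map of $P$ factors through $M_k(\C)$ by ucp maps. This is why \eqref{eq.main} applies to pairs of such subalgebras.

Given a countable alphabet $\cA$, we denote by $S$ the free monoid on $\cA$ and by $1 \in S$ the empty word. We put $\cF = \ell^2(S)$ and we let $\cF_0 \subset \cF$ be the algebra of finitely supported vectors. For $u \in S$, the isometries $\ell_u$ and $r_u$ of $\cF$ are given by $\ell_u \zeta = u \zeta$ and $r_u \zeta = \zeta u$. We use the same notation for families in $\cF$ as for families in $M$.

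\section{Concatenation on the full Fock space}\label{sec.fock}

The multiplication map $m : \cF_0 \ot \cF_0 \to \cF_0$ is unbounded. The main result of this section says that on products $vzw$ with a typical letter $z$, it is nearly bounded.

\begin{theorem}\label{thm.fock}
Let $\cA$ be countably infinite. Let $v = (v_i)_{i \in I}$ and $w = (w_j)_{j \in J}$ be families in $\cF_0$ with $|I|,|J| \leq k$ and such that
\begin{equation}\label{eq.contr}
\|v \zeta\| \leq \|\zeta\| \quad\text{and}\quad \|\zeta w\| \leq \|\zeta\| \quad\text{for all}\;\; \zeta \in \cF_0 \; .
\end{equation}
For all distinct letters $z_1,\ldots,z_d$ and every contraction $R$ on $\C^I \ot \C^J$, we have
$$\Bigl( \frac{1}{d} \sum_{s=1}^d \|R(v z_s w)\|^2 \Bigr)^{1/2} \leq \frac{3}{\sqrt{d}} + 2 \, \bigl(\log(14 k \sqrt{d})\bigr)^{1/2} \, \|R(v \ot w)\| \; .$$
\end{theorem}

We fix $v$ and $w$ as in the theorem. Note that $\|v\|,\|w\| \leq 1$. Choose a letter $\star$ that does not occur in any $v_i$ and replace $v_i$ by $\star\, v_i$. This changes neither the hypotheses nor the conclusion. We then replace $\cA$ by a finite subset containing $z_1,\ldots,z_d$ and all letters that occur in $v$ or $w$.

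Let $\Delta$ be the diagonal operator that multiplies a word of length $n$ by $|\cA|^{-n}$. Define
$$X = \Delta + \sum_{u \in S} \sum_{i \in I} |r_u^* v_i \rangle \langle r_u^* v_i| \quad\text{and}\quad Y = \Delta + \sum_{u \in S} \sum_{j \in J} |\ell_u^* w_j \rangle \langle \ell_u^* w_j| \; ,$$
where $|\zeta\rangle\langle\zeta|$ denotes the operator $\langle \,\cdot\, ,\zeta\rangle \zeta$. Both sums are finite. So each of $X$ and $Y$ has an orthonormal basis of eigenvectors that linearly spans $\cF_0$, with strictly positive eigenvalues. All functions of $X$ and $Y$ are therefore well defined on $\cF_0$ and preserve $\cF_0$. Since $\sum_z r_z^* \Delta r_z = \Delta = \sum_z \ell_z^* \Delta \ell_z$, we have
$$\sum_{z \in \cA} r_z^* X r_z \leq X \quad\text{and}\quad \sum_{z \in \cA} \ell_z^* Y \ell_z \leq Y \; .$$
This means that $a_z = X^{1/2} r_z X^{-1/2}$ and $b_z = Y^{1/2} \ell_z Y^{-1/2}$ extend to bounded operators with
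\begin{equation}\label{eq.col}
\sum_{z \in \cA} a_z^* a_z \leq 1 \quad\text{and}\quad \sum_{z \in \cA} b_z^* b_z \leq 1 \; .
\end{equation}
The vector $r_u^* v_i$ is a multiple of the empty word if $\star$ occurs in $u$, and it is orthogonal to the empty word otherwise. Hence the empty word is an eigenvector of $X$.

On $\cF_0 \ot \cF_0$, define
$$H = \log X \ot 1 - 1 \ot \log Y \quad\text{and}\quad \Lambda = \sum_{z \in \cA} r_z \ot \ell_z^* \; .$$
The partial isometry $\Lambda$ moves the cut one letter to the right. Put $f(s) = (1+e^{-s})^{-1}$ and define, for $t \in \R$,
$$A_t = f(H-t) \;\; , \quad D_t = A_t - \Lambda^* A_t \Lambda \;\; , \quad E_t = 1_{[t,t+1)}(H) \; .$$
Theorem \ref{thm.fock} is a consequence of the following two lemmas.

\begin{lemma}\label{lem.kato}
We have $\|m D_t \xi\| \leq \|\xi\|$ for all $t \in \R$ and $\xi \in \cF_0 \ot \cF_0$.
\end{lemma}

\begin{lemma}\label{lem.identity}
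There are linear maps $\Theta_z,\Theta'_z : \cF_0 \to \cF_0$, $z \in \cA$, such that for all $\zeta,\eta \in \cF_0$,
\begin{equation}\label{eq.identity}
\int_\R m D_t (1 \ot \ell_z) E_t (\zeta \ot \eta) \, dt = \zeta z \eta - (\Theta_z \zeta) \, \eta - \zeta \, (\Theta'_z \eta) \; ,
\end{equation}
and such that $\sum_z \|\Theta_z \zeta\|^2 \leq \|\zeta\|^2$ and $\sum_z \|\Theta'_z \eta\|^2 \leq \|\eta\|^2$.
\end{lemma}

We first deduce the theorem and then prove the lemmas.

\begin{proof}[Proof of Theorem \ref{thm.fock}]
Write $\xi = v \ot w$ and $\chi_z = \int_\R m D_t (1 \ot \ell_z) E_t \xi \, dt$, where the operators are applied to every entry of $\xi$. By \eqref{eq.identity} and \eqref{eq.contr},
$$\|vzw - \chi_z\| \leq \|\Theta_z v\| + \|\Theta'_z w\| \; .$$
It follows that
\begin{equation}\label{eq.error}
\Bigl( \sum_{z \in \cA} \|vzw - \chi_z\|^2 \Bigr)^{1/2} \leq \|v\| + \|w\| \leq 2 \; .
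\end{equation}

We next bound the relevant part of the spectrum of $H$. Since $X \geq |v_i\rangle\langle v_i|$, we have $\langle X^{-1} v_i,v_i \rangle \leq 1$, so that $\langle X^{-1} v,v \rangle \leq k$. By \eqref{eq.contr}, left multiplication by $v_{i'}$ is a contraction. Applying its adjoint to $v_i$ gives $\sum_u |\langle v_i , v_{i'} u \rangle|^2 \leq \|v_i\|^2$. Summing over $i$ and $i'$, we find that $\langle X v,v \rangle \leq k+1$. The same bounds hold for $Y$ and $w$. Therefore,
$$\langle (e^H + e^{-H}) \xi , \xi \rangle \leq 2k(k+1) \leq 4k^2 \quad\text{and thus}\quad \|E_t \xi\| \leq 2k \, e^{(1-|t|)/2} \; .$$
Put $L = 2 \log(14 k \sqrt{d})$. Then $\int_{|t| > L} \|E_t \xi\| \, dt \leq 8 \sqrt{e} \, k \, e^{-L/2} \leq d^{-1/2}$.

The operator $R$ acts on the indices, so it commutes with all operators that act on the entries. Also, $\int_\R \|E_t R \xi\|^2 \, dt = \|R\xi\|^2$. By Lemma \ref{lem.kato} and the Cauchy--Schwarz inequality on $[-L,L]$,
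$$\|R \chi_z\| \leq \int_\R \|E_t R \xi\| \, dt \leq \sqrt{2L} \, \|R \xi\| + d^{-1/2}$$
for every letter $z$. Together with \eqref{eq.error}, this proves the theorem.
\end{proof}

\subsection*{Proof of Lemma \ref{lem.kato}}

We have $e^{H/2} \Lambda e^{-H/2} = \sum_z (1 \ot b_z)^* (a_z \ot 1)$, which is a contraction by \eqref{eq.col}. So,
$$\|e^{H/2} \Lambda \xi\| \leq \|e^{H/2} \xi\| \quad\text{and}\quad \|\Lambda \xi\| \leq \|\xi\| \quad\text{for all}\;\; \xi \in \cF_0 \ot \cF_0 \; .$$
The first inequality is a form of \cite[Lemma 1]{LKH23}. Diagonalizing $H$, we see that
$$\langle A_t \xi,\xi \rangle = \min \bigl\{ e^{-t} \|e^{H/2} \xi_1\|^2 + \|\xi_2\|^2 \bigm| \xi_1,\xi_2 \in \cF_0 \ot \cF_0 \; , \; \xi_1 + \xi_2 = \xi \bigr\} \; .$$
Hence $\Lambda^* A_t \Lambda \leq A_t$, so that $0 \leq D_t \leq 1$.

Fix $c \in \cF_0$ and put $\psi = \sum_{u,u' \in S} c(uu') \, u \ot u'$. Then $\langle m \xi , c \rangle = \langle \xi,\psi \rangle$ for all $\xi \in \cF_0 \ot \cF_0$, and
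$$\psi = (1 \ot c) + \Lambda \psi \; .$$
The two terms belong to $1 \ot \cF$ and to its orthogonal complement. Since the empty word is an eigenvector of $X$, both subspaces are invariant under $A_t$. It follows that
$$\langle D_t \psi,\psi \rangle = \langle A_t \psi,\psi \rangle - \langle A_t \Lambda \psi,\Lambda \psi \rangle = \langle A_t (1 \ot c), 1 \ot c \rangle \leq \|c\|^2 \; .$$
By the Cauchy--Schwarz inequality for the positive operator $D_t$, we get that
$$|\langle m D_t \xi , c \rangle| = |\langle D_t \xi , \psi \rangle| \leq \|\xi\| \, \|c\| \; .$$
Since $c$ is arbitrary, the lemma is proved. \qed

\subsection*{Proof of Lemma \ref{lem.identity}}

Denote by $P_\alpha$ the eigenprojections of $\log X$ and by $Q_\beta$ those of $\log Y$. Define on $\cF_0$
\begin{align*}
\Theta_z &= \sum_{\alpha,\alpha'} \Bigl( \int_0^1 f(\alpha'-\alpha+q) \, dq \Bigr) P_{\alpha'} r_z P_\alpha \; , \\
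\Theta'_z &= \sum_{\beta,\beta'} \Bigl( \int_0^1 f(\beta'-\beta-q) \, dq \Bigr) Q_{\beta'} \ell_z Q_\beta \; .
\end{align*}
We have $\Lambda(1 \ot \ell_z) = r_z \ot 1$. The range of $A_t(r_z \ot 1)$ is orthogonal to $1 \ot \cF$, and on such vectors $m \Lambda^*$ equals $m$. Therefore,
$$m D_t (1 \ot \ell_z) = m A_t (1 \ot \ell_z) - m A_t (r_z \ot 1) \; .$$
To prove \eqref{eq.identity}, we may assume that $\zeta = P_\alpha \zeta$ and $\eta = Q_\beta \eta$. Then $E_t(\zeta \ot \eta)$ equals $\zeta \ot \eta$ if $t = \alpha - \beta - q$ with $0 \leq q < 1$, and it is zero otherwise. For these values of $t$, the integrand in \eqref{eq.identity} equals
$$\sum_{\beta'} f(\beta - \beta' + q) \; \zeta \, Q_{\beta'}(z \eta) \; - \; \sum_{\alpha'} f(\alpha' - \alpha + q) \; P_{\alpha'}(\zeta z) \, \eta \; .$$
Since $f(s) = 1 - f(-s)$, integrating over $q$ gives \eqref{eq.identity}.

The measure $d\mu(y) = (2 \cosh \pi y)^{-1} dy$ on $\R$ has total mass $1/2$ and satisfies
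$$f(s) = \frac{e^{s/2}}{2 \cosh(s/2)} = e^{s/2} \int_\R e^{iys} \, d\mu(y) \; .$$
Because $P_{\alpha'} a_z P_\alpha = e^{(\alpha'-\alpha)/2} P_{\alpha'} r_z P_\alpha$, and similarly for $b_z$, we obtain
\begin{align*}
\Theta_z &= \int_0^1 \int_\R e^{q/2 + iyq} \, X^{iy} a_z X^{-iy} \, d\mu(y) \, dq \; , \\
\Theta'_z &= \int_0^1 \int_\R e^{-q/2 - iyq} \, Y^{iy} b_z Y^{-iy} \, d\mu(y) \, dq \; .
\end{align*}
By \eqref{eq.col}, the maps $\zeta \mapsto (\Theta_z \zeta)_{z}$ and $\eta \mapsto (\Theta'_z \eta)_z$ have norm at most $\sqrt{e}/2 < 1$. \qed

\section{Large Fock subspaces}\label{sec.large}

Let $(M,\tau)$ be a tracial von Neumann algebra. We call a countably infinite subset $\cA \subset M$ an \emph{orthonormal alphabet} if the products $z_1 \cdots z_n$, indexed by all words in $\cA$ including the empty one, form an orthonormal family in $L^2(M)$. We then identify $\cF$ with their closed linear span, so that $\cF_0$ becomes a subalgebra of $M$. We denote by $p$ the orthogonal projection of $L^2(M)$ onto $\cF$.

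\begin{definition}\label{def.large}
We say that $(M,\tau)$ \emph{has large Fock subspaces} if for every $n \geq 1$, there exist an orthonormal alphabet containing at least $n$ unitaries, and unitaries $g_1,\ldots,g_n,h_1,\ldots,h_n \in M$, such that
\begin{equation}\label{eq.large}
\frac{1}{n^2} \sum_{a,b=1}^n \|(1-p)(g_a \xi h_b)\|^2 \leq \frac{2}{n} \, \|\xi\|^2 \quad\text{for all}\;\; \xi \in L^2(M) \; .
\end{equation}
\end{definition}

\begin{theorem}\label{thm.large}
A tracial von Neumann algebra that has large Fock subspaces is logarithmically coarse.
\end{theorem}

The projection $p$ need not preserve boundedness. So, to apply Theorem \ref{thm.fock}, we have to correct the projection of a column to $\cF$.

\begin{lemma}\label{lem.correct}
Let $\cA \subset M$ be an orthonormal alphabet and $0 < \delta \leq 1$. Let $v = (v_i)_{i \in I}$ be a column with $\|v - pv\| \leq \delta$. There is a family $\tilde v = (\tilde v_i)_{i \in I}$ in $\cF_0$ such that
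$$\|\tilde v - v\| \leq 6 \sqrt{\delta} \;\; , \quad \rho_{\tilde v} \leq 2 \rho_v \quad\text{and}\quad \|\tilde v \zeta\| \leq \|\zeta\| \;\;\text{for all}\;\; \zeta \in \cF_0 \; .$$
The same holds for a row $w$, with the last condition replaced by $\|\zeta \tilde w\| \leq \|\zeta\|$.
\end{lemma}

\begin{proof}
By passing to $M\op$, it suffices to treat columns. Put $v' = pv$ and $y = \sum_i v_i^* v'_i \in L^2(M)$. Since $v$ is a column, $\|y - 1\|_2 \leq \|v' - v\| \leq \delta$. For every word $u \neq 1$, the entries of $v'u$ belong to $\cF$ and $\tau(u)=0$. So,
$$\langle v' u , v' \rangle = \langle v' u, v \rangle = \tau(y u) = \tau((y-1)u) \; .$$
Bessel's inequality gives $\sum_{u \neq 1} |\langle v'u,v' \rangle|^2 \leq \delta^2$.

We now use the prediction argument behind the Wold decomposition. Put $\gamma = v' \oplus \sqrt{\delta} \, 1$ in $\cF \ot (\C^I \oplus \C)$. For every $\zeta \in \cF_0$ without constant term,
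$$|\langle \gamma \zeta , \gamma \rangle| \leq \delta \, \|\zeta\| \leq \sqrt{\delta} \, \|\gamma \zeta\| \; .$$
So the projection of $\gamma$ onto the closure $\cN$ of these vectors $\gamma \zeta$ has norm at most $\sqrt{\delta}$. Let $\theta$ be the projection of $\gamma$ onto $\cN^\perp$. For every word $u \neq 1$, we have $\theta u \in \cN$ and hence $\theta u \perp \theta$. It follows that $\theta u \perp \theta u'$ when one of the words $u,u'$ is a proper suffix of the other. When neither is a suffix of the other, $r_u$ and $r_{u'}$ have orthogonal ranges. Thus,
$$\|\theta \zeta\| = \|\theta\| \, \|\zeta\| \leq \sqrt{1+\delta} \, \|\zeta\| \quad\text{for all}\;\; \zeta \in \cF_0 \; .$$
Let $v''$ be the component of $(1+\delta)^{-1/2} \theta$ in $\cF \ot \C^I$. Then
\begin{equation}\label{eq.second}
\|v'' \zeta\| \leq \|\zeta\| \;\;\text{for all}\;\; \zeta \in \cF_0 \quad\text{and}\quad \|v'' - v\| < 3 \sqrt{\delta} \; ,
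\end{equation}
because $\|v''-v\| \leq \delta/2 + \sqrt{\delta} + \delta$.

The compact group $\mathbb{T}^\cA$ acts on $\cF$ by multiplying every letter by a scalar. This action is unitary and multiplicative, so it preserves the first condition in \eqref{eq.second}, which is closed and convex. Averaging $v''$ against a Fej\'er kernel in sufficiently many variables and of sufficiently high degree, we may therefore assume that $v''$ has its entries in $\cF_0$ and still satisfies \eqref{eq.second}.

Finally, we use the smoothing argument of \cite{DR09}. Write $\rho = \rho_v$ and $\sigma = \rho + \rho_{v''-v}$, so that $\rho_{v''} \leq 2 \sigma$. Put $c = \rho^{1/2} \sigma^{-1/2}$, with the inverse taken on the support of $\sigma$. Then $c$ is a contraction and $c \sigma^{1/2} = \rho^{1/2}$. Define $\tilde v = c v''$. We get that $\|\tilde v \zeta\| \leq \|\zeta\|$ and $\rho_{\tilde v} = c \rho_{v''} c^* \leq 2 \rho$. Since $\sigma^{1/2} \geq \rho^{1/2}$,
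$$\|v - cv\|^2 \leq \Tr\bigl((1-c) \sigma (1-c)^*\bigr) = \Tr\bigl((\sigma^{1/2} - \rho^{1/2})^2\bigr) \leq \Tr(\sigma - \rho) \leq 9 \delta \; .$$
Hence $\|\tilde v - v\| \leq \|v'' - v\| + \|cv - v\| \leq 6 \sqrt{\delta}$.
\end{proof}

\begin{lemma}\label{lem.product}
Let $v,w,\tilde v,\tilde w$ be as in Lemma \ref{lem.correct}. Then $\|vzw - \tilde v z \tilde w\| \leq 5 \delta^{1/4}$ for every unitary $z \in \cA$.
\end{lemma}

\begin{proof}
We have $\|vzw\| = 1$ and $\|\tilde v z \tilde w\| \leq \|\tilde w\| \leq 1$. Put $y = \sum_i v_i^* \tilde v_i$ and $y' = \sum_j \tilde w_j w_j^*$. Then $\|y-1\|_2$ and $\|y'-1\|_2$ are at most $6\sqrt{\delta}$, while $\|y'\|_2 \leq 1$. So the number
$$\langle \tilde v z \tilde w , vzw \rangle = \tau(z^* y z \, y')$$
lies within $12\sqrt{\delta}$ of $1$. It follows that $\|vzw - \tilde v z \tilde w\|^2 \leq 24 \sqrt{\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.large}]
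Fix $n$. Take an orthonormal alphabet with distinct unitary letters $z_1,\ldots,z_n$ and take unitaries $g_a,h_b$ as in Definition \ref{def.large}. We prove \eqref{eq.main} for the family of $N = n^3$ unitaries $h_b z_s g_{a'}$, where $1 \leq b,s,a' \leq n$.

Let $v$ be a column and $w$ a row, both with $k$ entries, and let $0 \leq T \leq 1$. Put $R = T^{1/2}$. The families $v^{ab} = g_a v h_b$ and $w^{a'b'} = g_{a'} w h_{b'}$ are again columns and rows, with the same operators $\rho_v$ and $\rho_w$. By \eqref{eq.kraus},
$$\om_{h_b z_s g_{a'}}(T) = \|R(v^{ab} z_s w^{a'b'})\|^2 \quad\text{for all}\;\; a,b,s,a',b' \; .$$
Put $\delta = n^{-1/4}$. Call a quadruple $(a,b,a',b')$ good if $\|(1-p)v^{ab}\| \leq \delta$ and $\|(1-p)w^{a'b'}\| \leq \delta$. By \eqref{eq.large} and Markov's inequality, the proportion of quadruples that are not good is at most $4 n^{-1/2}$.

For a good quadruple, Lemma \ref{lem.correct} gives families $\tilde v$ and $\tilde w$ satisfying \eqref{eq.contr} and
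$$\|R(\tilde v \ot \tilde w)\|^2 = \Tr\bigl((\rho_{\tilde v} \ot \rho_{\tilde w}) T\bigr) \leq 4 \, \om_{\rm c}(T) \; .$$
By Lemma \ref{lem.product} and Theorem \ref{thm.fock},
$$\Bigl( \frac{1}{n} \sum_{s=1}^n \om_{h_b z_s g_{a'}}(T) \Bigr)^{1/2} \leq 8 n^{-1/16} + 4 \, \bigl( \log(14 k \sqrt{n}) \; \om_{\rm c}(T) \bigr)^{1/2} \; .$$
For the other quadruples, the left hand side is at most $1$. Squaring and averaging over all quadruples, we conclude that
$$\frac{1}{n^3} \sum_{b,s,a'} \om_{h_b z_s g_{a'}}(T) \leq 4 n^{-1/2} + 128 \, n^{-1/8} + 32 \log(14 k \sqrt{n}) \; \om_{\rm c}(T) \; .$$
Given $\eps > 0$, it remains to choose $n$ large enough.
\end{proof}

\section{Free products, projection complexes and free submonoids}\label{sec.examples}

We now show that the factors in Theorem \ref{thm.A} satisfy the hypothesis of Theorem \ref{thm.large}.

\begin{proposition}\label{prop.free}
Let $M_1$ and $M_2$ be diffuse tracial von Neumann algebras with separable predual. Then $M_1 * M_2$ has large Fock subspaces.
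\end{proposition}

\begin{proof}
Fix $n$ and Haar unitaries $u_i \in M_i$. By the Gram--Schmidt procedure, there is an orthonormal basis $B_i \subset M_i$ of $L^2(M_i) \ominus \C 1$ containing $u_i,\ldots,u_i^n$. Then $\cA = B_1 B_2$ is an orthonormal alphabet with at least $n$ unitaries.

Let $q_1$ be the projection onto the closed span of $1$ and the reduced words that begin in $M_2$. Let $q_2$ be the projection onto the closed span of $1$ and the reduced words that end in $M_1$. Then $1-p \leq q_1 + q_2$. Left multiplication by a nonzero power of $u_1$ maps the range of $q_1$ into its orthogonal complement. So, $\sum_a \|q_1(u_1^a \xi)\|^2 \leq \|\xi\|^2$ for all $\xi$. In the same way, $\sum_b \|q_2(\xi u_2^b)\|^2 \leq \|\xi\|^2$. Thus \eqref{eq.large} holds with $g_a = u_1^a$ and $h_b = u_2^b$.
\end{proof}

\begin{proposition}\label{prop.group}
Let $\Gamma$ be a countable icc acylindrically hyperbolic group. There exist a submonoid $S \subset \Gamma$ that is free on an infinite basis, and sequences $(g_a)_{a \geq 1}$, $(h_b)_{b \geq 1}$ in $\Gamma$, with the following property: for all $g \in \Gamma$ and $n \geq 1$, we have $g_a g h_b \in S$ for all but at most $2n$ pairs $(a,b) \in \{1,\ldots,n\}^2$. In particular, $L(\Gamma)$ has large Fock subspaces.
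\end{proposition}

We use the following known structure. There are a proper malnormal infinite cyclic subgroup $\langle h \rangle < \Gamma$, a constant $\theta > 0$ and, for every $Y$ in $\bY = \Gamma/\langle h \rangle$, a function $d_Y : (\bY \setminus \{Y\})^2 \to [0,+\infty)$ with these properties.
\begin{enumerate}
\item[(P1)] $d_Y$ is symmetric and satisfies the triangle inequality, and $d_Y(X,X) \leq \theta$.
\item[(P2)] If $d_Y(X,Z) > \theta$, then $d_Z(X,W) = d_Z(Y,W)$ for all $W \neq Z$.
\item[(P3)] For all $X,Z$, there are only finitely many $Y$ with $d_Y(X,Z) > \theta$.
\item[(P4)] $d_{gY}(gX,gZ) = d_Y(X,Z)$ for all $g \in \Gamma$.
\item[(P5)] Writing $Y_0 = \langle h \rangle$, we have $d_{Y_0}(X,h^m X) \to \infty$ as $|m| \to \infty$, for every $X \neq Y_0$.
\end{enumerate}
Indeed, $\Gamma$ has no nontrivial finite normal subgroup. So by \cite[Section 6]{DGO17}, it contains a loxodromic WPD element $h$ whose maximal elementary subgroup equals $\langle h \rangle$. This subgroup is almost malnormal and torsion free, hence malnormal. The nearest point projections between the translates of a quasi-axis of $h$ satisfy the projection axioms of \cite{BBF15} (see also \cite[Section 4.5]{DGO17}), and they satisfy (P5) because $h$ translates along its quasi-axis. By \cite[Theorem 4.1]{BBFS19}, an equivariant modification of the projection distances by a uniformly bounded amount satisfies the strong axioms (P1)--(P3).

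We write $X \equiv_Z Y$ if $d_Z(X,\,\cdot\,) = d_Z(Y,\,\cdot\,)$ and we put $K = 2\theta$. We call distinct $X,Z \in \bY$ \emph{adjacent} if there is no $Y$ with $d_Y(X,Z) > K$. A \emph{chain} is a sequence $X_0,\ldots,X_m$, $m \geq 1$, in which consecutive terms are distinct and $d_{X_i}(X_{i-1},X_{i+1}) > K$ for all $0<i<m$. A \emph{standard path} is a chain whose consecutive terms are adjacent. The next lemma is essentially contained in \cite[Sections 2 and 3]{BBFS19}. We include a proof for the convenience of the reader.

\begin{lemma}\label{lem.paths}
\begin{enumerate}
\item The terms of a chain are distinct, and for $i<j$, we have $X_i \equiv_{X_j} X_{j-1}$ and $X_j \equiv_{X_i} X_{i+1}$.
\item Any two distinct elements of $\bY$ are joined by a unique standard path.
\end{enumerate}
\end{lemma}

\begin{proof}
1.\ We use induction on $j-i$, the case $j-i=1$ being trivial. For $j-i \geq 2$, the induction hypothesis gives $d_{X_{j-1}}(X_i,X_j) = d_{X_{j-1}}(X_{j-2},X_j) > K$. So $X_i \neq X_j$ by (P1) and $X_i \equiv_{X_j} X_{j-1}$ by (P2). The other relation follows by reversing the chain. In particular,
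\begin{equation}\label{eq.chain}
d_{X_j}(X_i,X_l) > K \;\;\text{if}\;\; i<j<l \;\; , \quad\text{and}\quad d_{X_j}(X_i,X_l) \leq \theta \;\;\text{if}\;\; i,l < j \; .
\end{equation}

2.\ Let $X \neq Z$. By \eqref{eq.chain} and (P3), there is a chain from $X$ to $Z$ of maximal length. If $d_Y(X_i,X_{i+1}) > K$ for some $Y$ and $i$, then by (P2), inserting $Y$ between $X_i$ and $X_{i+1}$ gives a longer chain. So this chain is a standard path.

Now let $X_0,\ldots,X_m$ be any standard path from $X$ to $Z$. Assume that $d_Y(X,Z) > K$ and that $Y$ is not on the path. For $0<j<m$, it follows from \eqref{eq.chain} and the triangle inequality that $d_{X_j}(X,Y) > \theta$ or $d_{X_j}(Z,Y) > \theta$. By (P2), every term of the path satisfies $X_j \equiv_Y X$ or $X_j \equiv_Y Z$. So there is a $j$ with $X_j \equiv_Y X$ and $X_{j+1} \equiv_Y Z$. Then $d_Y(X_j,X_{j+1}) > K$, which contradicts adjacency. Hence the interior terms of the path are precisely the $Y$ with $d_Y(X,Z) > K$. By \eqref{eq.chain}, $Y$ precedes $Y'$ if and only if $d_Y(X,Y') > K$. So the path is unique.
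\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.group}]
By Lemma \ref{lem.paths}, there is an element $Y_1 = t Y_0$ that is adjacent to $Y_0$. Denote by $\be$ the ordered pair $(Y_0,Y_1)$. Its stabilizer is trivial by malnormality. We refer to the ordered pairs of consecutive terms of a path as its edges.

Let $S$ be the set of all $g \in \Gamma$ for which there is a standard path with first edge $\be$ and last edge $g \be$. Gluing paths along a common edge, we see that $S$ is a submonoid. The path of $g \in S$ is unique by Lemma \ref{lem.paths}. Let $\cA \subset S$ consist of the elements whose path has exactly two edges in $\Gamma \be$. If the edges in $\Gamma \be$ on the path of $g$ are, in order, $\be = \gamma_0 \be, \gamma_1 \be , \ldots , \gamma_m \be = g \be$, then $g$ is the product of the elements $\gamma_{i-1}^{-1} \gamma_i \in \cA$. Conversely, if $g = z_1 \cdots z_m$ with $z_i \in \cA$, then gluing shows that these edges are precisely the $z_1 \cdots z_i \be$, $0 \leq i \leq m$. Since $\be$ has trivial stabilizer, the factorization is unique. So $S$ is free on $\cA$.

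By (P4) and (P5), we can choose $r$ so large that the elements $g_a = t h^{ra} t^{-1}$ and $h_b = h^{rb}$ satisfy
$$d_{Y_1}(g_a^{-1} Y_0 , g_{a'}^{-1} Y_0) > 2K \quad\text{and}\quad d_{Y_0}(h_b Y_1,h_{b'} Y_1) > 2K$$
whenever $a \neq a'$ and $b \neq b'$. Note that $g_a$ fixes $Y_1$ and that $h_b$ fixes $Y_0$. By the triangle inequality, we get the following.
\begin{itemize}
\item[$(*)$] For every $Z \neq Y_1$, we have $d_{Y_1}(g_a^{-1} Y_0,Z) > K$ for all but at most one $a$. For every $Z \neq Y_0$, we have $d_{Y_0}(Z,h_b Y_1) > K$ for all but at most one $b$.
\end{itemize}

Fix $g \in \Gamma$ and write $g' = g_a g h_b$. First assume that $g Y_0 = Y_1$. Then $g' Y_0 = Y_1$, and $Y_0,Y_1,g'Y_1$ is a standard path as soon as $d_{Y_1}(g_a^{-1} Y_0, g h_b Y_1) > K$. By $(*)$, for every $b$ we thus have $g' \in \cA$ for all but at most one $a$. Taking $g=t$, we also see that $\cA$ is infinite.

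Next assume that $g Y_0 \neq Y_1$, so that $g' Y_0 \neq Y_1$. By $(*)$, after excluding one value of $a$ and one value of $b$, we have
$$d_{Y_1}(Y_0,g'Y_0) = d_{Y_1}(g_a^{-1} Y_0 , g Y_0) > K \quad\text{and}\quad d_{g'Y_0}(Y_1,g'Y_1) = d_{Y_0}(g^{-1} Y_1 , h_b Y_1) > K \; .$$
By part 1 of Lemma \ref{lem.paths}, the standard path from $Y_1$ to $g'Y_0$ remains standard when we add $Y_0$ at its beginning and $g'Y_1$ at its end. So $g' \in S$.

In both cases, at most $2n$ pairs $(a,b) \in \{1,\ldots,n\}^2$ are excluded. The canonical unitaries $u_z$, $z \in \cA$, form an orthonormal alphabet in $L(\Gamma)$ with $\cF = \ell^2(S)$, and \eqref{eq.large} follows by summing over $g \in \Gamma$ with the weights $|\xi(g)|^2$.
\end{proof}

\section{Optimality and the proofs of Theorems \ref{thm.A} and \ref{thm.B}}

The logarithm is attained in every II$_1$ factor. The construction hides $x$ at an unknown position in a random word, an idea familiar from the convex split lemma of \cite{ADJ17}.

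\begin{proposition}\label{prop.optimal}
Let $M$ be a II$_1$ factor and $F \subset M$ a finite set of unitaries. There is a $C>0$ such that for every $n \geq 2$, we can find a column $v$ and a row $w$ with $k$ entries, where $n \leq k \leq C^n$, and a projection $T$ satisfying
$$T(vxw) = vxw \;\;\text{for all}\;\; x \in \lspan F \quad\text{and}\quad \om_{\rm c}(T) \leq C/n \; .$$
\end{proposition}

\begin{proof}
Write $|F|^{-1} \sum_{x \in F} |x\rangle\langle x| = \sum_{s=1}^d \lambda_s |e_s\rangle\langle e_s|$, where $(e_s)$ is an orthonormal basis of $\lspan F$ and $\lambda_s > 0$. Then $\sum_s \lambda_s = 1$ and $\sum_s \lambda_s e_s^* e_s = 1 = \sum_s \lambda_s e_s e_s^*$. For a word $a = a_1 \cdots a_j$ in $\{1,\ldots,d\}$, put $\lambda_a = \lambda_{a_1} \cdots \lambda_{a_j}$. Let $I$ be the set of words of length less than $n$, so that $n \leq |I| \leq (d+1)^n$. For every unitary $y \in M$, we get a column and a row indexed by $I$ by putting
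$$v_a = (\lambda_a/n)^{1/2} \, e_{a_1} y \cdots e_{a_j} y \quad\text{and}\quad w_a = (\lambda_a/n)^{1/2} \, y e_{a_1} \cdots y e_{a_j} \; .$$
For a letter $s$ and a word $c$ of length $m$, $1 \leq m < 2n$, let $\eta_{c,s} \in \C^I \ot \C^I$ be the indicator function of $\{(a,b) \mid asb = c\}$. Then
$$v e_s w = \frac{1}{n} \sum_c (\lambda_c/\lambda_s)^{1/2} \; e_{c_1} y e_{c_2} \cdots y e_{c_m} \ot \eta_{c,s} \; .$$
So the projection $T$ onto the span of all $\eta_{c,s}$ fixes $vxw$ for all $x \in \lspan F$.

By \cite{Po95}, the ultrapower of $M$ contains a Haar unitary that is free from the von Neumann algebra generated by $F$. For such a unitary, the products $e_{a_1} y \cdots e_{a_j} y$ are orthonormal, and so are the products $y e_{a_1} \cdots y e_{a_j}$. We can thus choose $y \in M$ such that $\rho_v \ot \rho_w$ is arbitrarily close to the diagonal matrix with entries $\lambda_a \lambda_b / n^2$. Every nonzero $\eta_{c,s}$ is an eigenvector of this matrix, with eigenvalue $\lambda_c/(\lambda_s n^2)$. These eigenvalues sum to less than $2 n^{-1} \sum_s \lambda_s^{-1}$. Since $T$ does not depend on $y$, the same bound holds for $\om_{\rm c}(T)$ when $y$ is chosen well.
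\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
The first statement follows from Theorem \ref{thm.large} and Propositions \ref{prop.free} and \ref{prop.group}. For the second, apply Proposition \ref{prop.optimal} to $F = \{x_1,\ldots,x_N\}$. The left hand side of \eqref{eq.main} then equals $1$, while $k \to \infty$ and $\om_{\rm c}(T) = O(1/\log k)$ as $n \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
We only use that $M$ is logarithmically coarse. Taking $\eps = 1/2$ in \eqref{eq.main}, we find unitaries $x_1,\ldots,x_N$ and $c_0>0$ such that for all $k$, $\varphi$, $\psi$ and $T$,
\begin{equation}\label{eq.test}
\om_{x_i}(T) \geq 3/4 \;\;\text{for all}\;\; i \quad\Longrightarrow\quad \om_{\rm c}(T) \geq c_0/\log k \; .
\end{equation}

1.\ Let $\nu_i$ be the probability measure on $[0,1]^2$ given by $\int a \ot b \, d\nu_i = \tau(x_i^* a x_i b)$. It is absolutely continuous with respect to the left-right measure. A set of packing dimension less than $2$ is covered by countably many compact sets of upper box dimension less than $2$. If the left-right measure were concentrated on such a set, a finite union $E$ of these compact sets would satisfy $\nu_i(E) \geq 3/4$ for all $i$. Divide $[0,1]^2$ into $k^2$ equal squares and let $T$ be the indicator function of the union of the squares that meet $E$. Then $\om_{x_i}(T) \geq 3/4$, while $\om_{\rm c}(T) \leq k^{-\gamma}$ for some $\gamma > 0$ and all large $k$. This contradicts \eqref{eq.test}.

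2.\ The factor constructed in \cite[Section 7]{KV16} contains $A = L^\infty(K)$, where $K$ is the inverse limit of finite groups $K_n$. Its $L^2$-space is the direct sum of $A$-bimodules $H^{\ot_A r}$, $r \geq 0$. The $r$'th summand is supported on the pairs $(xy,x)$ with $y \in (F \cup F^{-1})^r$, for a closed subset $F \subset K$. The elements of the image $F_n \subset K_n$ of $F$ satisfy no relation of length at most $n$. In particular, $|F_n|^{\lfloor n/2 \rfloor} \leq |K_n|$.

Assume that this factor is $M$. Choose $r$ such that every $x_i$ lies within distance $1/2$ of the sum of the summands of degree at most $r$. Apply \eqref{eq.test} to the subalgebra $\ell^\infty(K_n) \subset A$ and to the indicator function $T$ of $\{(xy,x) \mid x \in K_n, y \in (F_n \cup F_n^{-1} \cup \{e\})^r\}$. We have $\om_{x_i}(T) \geq 3/4$, while
$$\om_{\rm c}(T) \leq (3|F_n|)^r / |K_n| \leq 3^r \, |K_n|^{-1/2}$$
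for all large $n$. Since $|K_n| \to \infty$, this is a contradiction.

3.\ Fix a finite generating set of $G$. Let $B_n$ be the ball and $\sigma_n$ the size of the sphere of radius $n$. Put $\kappa = \lim_n \sigma_n^{1/n}$ and $\alpha_n = \kappa^{-n} \sigma_n$. The sequence $(\alpha_n)$ is submultiplicative, grows subexponentially and satisfies $\alpha_n \geq 1$. We have to prove that it is bounded.

Put $Z_n = \alpha_0 + \cdots + \alpha_n$ and $\pi(g) = \kappa^{-|g|}/Z_n$ for $g \in B_n$. Define a column and a row indexed by $B_n$ by $v_g = w_g = \pi(g)^{1/2} u_g$. Then $\rho_v \ot \rho_w$ is diagonal, with entries $\pi(g)\pi(h)$. Fix $r$ such that every $x_i$ lies within distance $1/4$ of $\ell^2(B_r)$. For $s \in B_r$, we have
$$v u_s w = \sum_{c \in B_{2n+r}} u_c \ot \eta_{c,s} \; ,$$
where $\eta_{c,s}$ is supported on $\{(g,h) \mid gsh = c\}$. For fixed $s$, these supports are disjoint, and on the support of $\eta_{c,s}$ we have $\pi(g)\pi(h) \leq \kappa^{r-|c|}/Z_n^2$. So the projection $T_s$ onto the span of the vectors $\eta_{c,s}$, $c \in B_{2n+r}$, fixes $v u_s w$ and satisfies $\om_{\rm c}(T_s) \leq \kappa^r Z_{2n+r}/Z_n^2$.

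Put $\gamma = (16|B_r|)^{-1}$ and let $T$ be the spectral projection of $\sum_s T_s$ for the interval $[\gamma,+\infty)$. Then $\|(1-T)T_s\| \leq \sqrt{\gamma}$ for all $s \in B_r$, so that
$$\|(1-T)(v x_i w)\| \leq 1/4 + \sqrt{|B_r| \gamma} = 1/2 \; .$$
Also, $T \leq \gamma^{-1} \sum_s T_s$ and $\log |B_n| = O(n)$. So \eqref{eq.test} gives a constant $C$ such that
$$Z_n^2 \leq C \, (n+r) \, Z_{2n+r} \quad\text{for all}\;\; n \geq 1 \; .$$
The numbers $\beta_n = Z_n/(2C(n+r))$ thus satisfy $\beta_{2n+r} \geq \beta_n^2$. If $\beta_n > 1$ for some $n$, iterating this inequality contradicts the subexponential growth of $Z_n$. So $Z_n \leq 2C(n+r)$ for all $n \geq 1$. Finally, $\alpha_n^{1/2} \leq (\alpha_j \alpha_{n-j})^{1/2} \leq (\alpha_j + \alpha_{n-j})/2$ for $0 \leq j \leq n$. Averaging over $j$ gives $\alpha_n^{1/2} \leq Z_n/(n+1)$, which is bounded.
\end{proof}

\begin{remark}
Logarithmic coarseness also implies two classical indecomposability properties. Both follow from \eqref{eq.test} after approximating the $x_i$ in $\|\cdot\|_2$.

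Suppose first that $M = M_1 \mathbin{\overline{\otimes}} M_2$ with $M_1,M_2$ of type II$_1$. The tensor product of the data given by Proposition \ref{prop.optimal} for $M_1$ and $M_2$ satisfies $\om_{\rm c}(T) = O(n^{-2})$ and $\log k = O(n)$, which is impossible. Suppose next that $A \subset M$ is a Cartan subalgebra, normalized by unitaries $u_1,\ldots,u_r$. Take a partition $p_1,\ldots,p_n \in A$ into projections of equal trace. The projection $T = \bigvee_t \sum_j p_j \ot u_t^* p_j u_t$ fixes $\lspan\{u_1,\ldots,u_r\}$, involves subalgebras of dimension at most $n^r$ and satisfies $\om_{\rm c}(T) \leq r/n$. This is again impossible.

So the factors in Theorem \ref{thm.A} are prime and have no Cartan subalgebra. For hyperbolic groups, this is due to \cite{Oz04,CS13}, and for free products to \cite{Pe09,Io15}. For acylindrically hyperbolic groups, primeness is proved in \cite{Ch26} assuming exactness, and weakly compact Cartan subalgebras are excluded by \cite{OTY26}.
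\end{remark}

\begin{thebibliography}{BBFS19}\setlength{\itemsep}{0pt}

\bibitem[ADJ17]{ADJ17} A. Anshu, V.K. Devabathini and R. Jain, Quantum communication using coherent rejection sampling. {\it Phys. Rev. Lett.} {\bf 119} (2017), 120506.

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups. {\it Publ. Math. IH\'ES} {\bf 122} (2015), 1--64.

\bibitem[BBFS19]{BBFS19} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, Acylindrical actions on projection complexes. {\it Enseign. Math.} {\bf 65} (2019), 1--32.

\bibitem[Ch26]{Ch26} I. Chifan, Primeness for von Neumann algebras arising from negatively curved groups. arXiv:2612.21612.

\bibitem[CS13]{CS13} I. Chifan and T. Sinclair, On the structural theory of II$_1$ factors of negatively curved groups. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 46} (2013), 1--33.

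\bibitem[DGO17]{DGO17} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. {\it Mem. Amer. Math. Soc.} {\bf 245} (2017), no.\ 1156.

\bibitem[DR09]{DR09} N. Datta and R. Renner, Smooth entropies and the quantum information spectrum. {\it IEEE Trans. Inform. Theory} {\bf 55} (2009), 2807--2815.

\bibitem[Dy97]{Dy97} K. Dykema, Two applications of free entropy. {\it Math. Ann.} {\bf 308} (1997), 547--558.

\bibitem[GP98]{GP98} L. Ge and S. Popa, On some decomposition properties for factors of type II$_1$. {\it Duke Math. J.} {\bf 94} (1998), 79--101.

\bibitem[Ha18]{Ha18} B. Hayes, $1$-bounded entropy and regularity problems in von Neumann algebras. {\it Int. Math. Res. Not.} (2018), 57--137.

\bibitem[HJKE21]{HJKE21} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, Property (T) and strong $1$-boundedness for von Neumann algebras. arXiv:2107.03278.

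\bibitem[Io15]{Io15} A. Ioana, Cartan subalgebras of amalgamated free product II$_1$ factors. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 48} (2015), 71--130.

\bibitem[Ka68]{Ka68} T. Kato, Smooth operators and commutators. {\it Studia Math.} {\bf 31} (1968), 535--546.

\bibitem[KV16]{KV16} A.S. Krogager and S. Vaes, Thin II$_1$ factors with no Cartan subalgebras. arXiv:1611.02138.

\bibitem[LKH23]{LKH23} T.-C. Lin, I.H. Kim and M.-H. Hsieh, A new operator extension of strong subadditivity of quantum entropy. {\it Lett. Math. Phys.} {\bf 113} (2023). arXiv:2211.13372.

\bibitem[Os16]{Os16} D. Osin, Acylindrically hyperbolic groups. {\it Trans. Amer. Math. Soc.} {\bf 368} (2016), 851--888.

\bibitem[OTY26]{OTY26} D. Osin, K. Toyosawa and Z. Yang, A paradoxical route from hyperbolic geometry to proper proximality. arXiv:2609.21896.

\bibitem[Oz04]{Oz04} N. Ozawa, Solid von Neumann algebras. {\it Acta Math.} {\bf 192} (2004), 111--117.

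\bibitem[Pe09]{Pe09} J. Peterson, $L^2$-rigidity in von Neumann algebras. {\it Invent. Math.} {\bf 175} (2009), 417--433.

\bibitem[Po95]{Po95} S. Popa, Free-independent sequences in type II$_1$ factors and related problems. {\it Ast\'erisque} {\bf 232} (1995), 187--202.

\bibitem[Po16]{Po16} S. Popa, Constructing MASAs with prescribed properties. arXiv:1610.08945.

\bibitem[Vo96]{Vo96} D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras. {\it Geom. Funct. Anal.} {\bf 6} (1996), 172--199.

\bibitem[Ya19]{Ya19} W. Yang, Statistically convex-cocompact actions of groups with contracting elements. {\it Int. Math. Res. Not.} (2019), 7259--7323.

\end{thebibliography}

\end{document}
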